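\documentclass[a4paper]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\def\K{\mathbb{K}}
\def\X{\mathfrak{X}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\g{\mathfrak{g}}
\def\gl{\mathfrak{gl}}
\def\diff{\mathsf{d}}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Singular points of Nijenhuis tensors and Poisson geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify analytic Nijenhuis tensors, and Poisson-Nijenhuis structures with invertible Poisson tensor, near an arbitrary point. They correspond bijectively to one-parameter families of Lie algebroids, respectively of Poisson structures, on a space whose dimension is the number of Jordan blocks. We deduce a stability criterion, new series of stable singularities, and the solution of the analytic linearization problem for left-symmetric algebras with a right identity.
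\end{abstract}

\maketitle

\section*{Introduction}

A Nijenhuis tensor $N$ on a manifold $M$ deforms the Lie algebroid structure $\mu$ of $TM$ into a second structure $\mu^N$, compatible with the first. Kosmann-Schwarzbach and Magri \cite{KM} built the theory of Poisson-Nijenhuis structures on this fact. Azimi, Laurent-Gengoux and Nunes da Costa \cite{ALN} turned it into a definition that makes sense for every $L_\infty$-algebra. In these works one starts from a Nijenhuis tensor and obtains a deformation. The converse questions are which deformations arise in this way, and whether they determine the tensor.

These questions turn out to contain a basic problem of the subject, the local description of Nijenhuis tensors. At generic points there are normal forms, for tensors and for pairs of compatible symplectic forms, due to Turiel \cite{Tur94, Tur96}. Bolsinov, Konyaev and Matveev \cite{BKM} placed the singular points, where the Jordan type changes, at the centre of their programme; see also \cite{BMMT}. They obtained companion forms when each eigenvalue has a single Jordan block \cite{BKM3}, and proved stability when the coefficients of the characteristic polynomial are local coordinates \cite{BKM}. At a point where $N$ vanishes, its linear part is a left-symmetric algebra, and one asks for which algebras $N$ is necessarily linearizable. This was studied in dimension two by Konyaev \cite{Kon} and proved for the diagonal algebra in \cite{BKM}. We know of no published result that covers arbitrary singular points.

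In this paper we treat all of them, in the analytic category. We may assume that $N(0)$ is nilpotent, say with $r$ Jordan blocks. The idea is to keep the whole pencil $\mu^N-\lambda\mu$ and to restrict it to a transversal of dimension $r$. The result is a family of Lie algebroids of rank $r$, which is no longer linear in $\lambda$. We prove that this family determines $N$, and that \emph{every} family whose anchor at the origin vanishes for $\lambda=0$ and is invertible for $\lambda\neq0$ occurs (Theorem \ref{thm:main}). The tensor is recovered by a Weierstrass division. In the same way, Poisson-Nijenhuis structures with invertible Poisson tensor are classified by families of Poisson structures (Theorem \ref{thm:poisson}).

We give several applications. Up to a trivial factor, every Lie algebroid with generically invertible anchor is a Nijenhuis deformation of a tangent bundle, and every generically symplectic Poisson structure is compatible with a symplectic one. A Nijenhuis tensor is stable if and only if its family is (Theorem \ref{thm:stable}). This produces infinite series of stable singularities out of simple plane curves and of Dynkin quivers. Finally, a left-symmetric algebra with a right identity forces linearization if and only if its left multiplications form a rigid Lie algebra of matrices (Theorem \ref{thm:lin}). For a semisimple associative algebra, this happens exactly when it is commutative.

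Recovering a structure as a space of curves is an idea from twistor theory. Gelfand and Zakharevich \cite{GZ} used it to identify even-dimensional bi-Hamiltonian manifolds in general position with Hilbert schemes of surfaces; see also \cite{Bie}. This is the closest earlier result, and it corresponds to Example \ref{ex:surface} below. Merkulov \cite{Mer} related formal Nijenhuis tensors to contractible differential graded manifolds, and Bolsinov and Izosimov \cite{BI} used the linear part of the transverse structure of a Poisson pencil. We should also say what is not done here. We make no claim in the $C^\infty$ category. Nor can our classification be turned into a finite list, since it contains that of free divisors (Example \ref{ex:free}).

The paper has five sections. Section 1 introduces families of Lie algebroids and their pull-backs. In Section 2 we construct the Nijenhuis tensor of a family, prove the classification and give the first examples. Section 3 deals with Poisson-Nijenhuis structures and Section 4 with stability. Section 5 is about linearization.

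\section{Nijenhuis tensors and families of Lie algebroids}

In this section we describe a Nijenhuis tensor by a module of vector fields depending on a parameter, and we define pull-backs of such modules. We begin with some conventions.

The field $\K$ is $\mathbb R$ or $\mathbb C$. Manifolds, maps and tensors are $\K$-analytic germs at the origin of a vector space. If $M$ has coordinates $x=(x_1,\dots,x_m)$, then $\X_M=\K\{x\}^m$ is its module of vector fields, and $\X_M\{\lambda\}=\K\{x,\lambda\}^m$ is the module of vector fields depending on $\lambda$. Unless otherwise stated, brackets and differentials do not act on parameters.

For a $(1,1)$-tensor $N$, the deformed bracket and the torsion are
$$[X,Y]_N=[NX,Y]+[X,NY]-N[X,Y],\qquad T_N(X,Y)=[NX,NY]-N[X,Y]_N,$$
and $N$ is \emph{Nijenhuis} if $T_N=0$. By the splitting theorem of \cite{BKM}, a Nijenhuis germ is a product of germs for which $N(0)$ has either one eigenvalue in $\K$ or, if $\K=\mathbb R$, one pair of non-real eigenvalues. A factor of the second kind is a holomorphic Nijenhuis germ \cite{BKM}. Since $T_{N-c}=T_N$ for a constant $c$, nothing is lost by assuming, as we do from now on, that $N(0)$ is \emph{nilpotent}.

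\begin{lem}\label{lem:div}
Let $\rho$ be a square matrix with entries in $\K\{x,\lambda\}$, such that $\det\rho(0,\lambda)$ vanishes to finite order $n$ at $\lambda=0$. Then $\coker\rho$ is a free $\K\{x\}$-module of rank $n$. A set of $n$ elements is a basis if and only if it restricts, at $x=0$, to a basis of the vector space $\coker\rho(0,\lambda)$.
\end{lem}
\begin{proof}
The cokernel is annihilated by $\det\rho$, so it is a finite $\K\{x\}$-module by the Weierstrass preparation theorem. The matrix $\rho$ is a resolution of it by flat $\K\{x\}$-modules, and $\rho(0,\lambda)$ is injective. Hence $\mathrm{Tor}_1^{\K\{x\}}(\coker\rho,\K)=0$ and $\coker\rho$ is free. The Smith normal form gives $\dim\coker\rho(0,\lambda)=n$, and the last assertion is Nakayama's lemma.
\end{proof}

Set $\F_N:=(N-\lambda)\X_M\{\lambda\}$. Lemma \ref{lem:div}, applied to $N-\lambda$, gives
\begin{equation}\label{eq:split}
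\X_M\{\lambda\}=\X_M\oplus\F_N .
\end{equation}

\begin{prop}\label{prop:inv}
The module $\F_N$ determines $N$. It is closed under the Lie bracket if and only if $N$ is Nijenhuis.
\end{prop}
\begin{proof}
For $X\in\X_M$, the first component of $\lambda X$ in (\ref{eq:split}) is $NX$. For $X,Y\in\X_M$ we have
$$[(N-\lambda)X,(N-\lambda)Y]=T_N(X,Y)+(N-\lambda)[X,Y]_{N-\lambda},$$
so the first component of this bracket is $T_N(X,Y)$.
\end{proof}

\begin{defn}
Let $\dim Y=r$. A \emph{family} on $Y$ is a submodule $\F\subset\X_Y\{\lambda\}$, closed under the Lie bracket and generated by the columns of an $r\times r$ matrix $\rho(y,\lambda)$ with $\det\rho(0,\lambda)\not\equiv0$. We set
$$\nu(\F):=\X_Y\{\lambda\}/\F,\qquad Q(\F):=\coker\rho(0,\lambda).$$
The dimension of $Q(\F)$ is the \emph{degree} of $\F$. The family is \emph{minimal} if $\rho(0,0)=0$.
\end{defn}

The columns of $\rho$ form a basis of $\F$. Thus a family is the same thing as a $\lambda$-dependent Lie algebroid structure of rank $r$, with anchor $\rho$ invertible at the origin for small $\lambda\neq0$. In the notation of \cite{ALN}, the family $\F_N$ is $\mu^N-\lambda\mu$. By (\ref{eq:split}), $Q(\F_N)=T_0M$, with $\lambda$ acting as $N(0)$.

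A \emph{$\lambda$-map} $s:M\to Y$ is a germ $s(x,\lambda)$ with $s(0,0)=0$. It is \emph{pointed} if $s(0,\lambda)\equiv0$. Such maps are composed with $\lambda$ fixed. An \emph{isomorphism} of families is an invertible pointed $\lambda$-map carrying one to the other.

Let $s^*\nu(\F)$ be the cokernel of $\rho(s(x,\lambda),\lambda)$. The \emph{pull-back} of $\F$ is
$$s^!\F:=\ker\big(\diff s:\X_M\{\lambda\}\to s^*\nu(\F)\big).$$
We say that $s$ is \emph{transverse} if this map is onto, that is, if $\im\diff s(0,0)+\im\rho(0,0)=T_0Y$.

\begin{lem}\label{lem:pull}
Let $\F$ be a family on $Y$ and $s:M\to Y$ a $\lambda$-map.
\begin{enumerate}
\item[(i)] The module $s^!\F$ is closed under the Lie bracket.
\item[(ii)] If $s$ is transverse, then $\nu(s^!\F)\simeq s^*\nu(\F)$, and $(s\circ s')^!\F=s'^!s^!\F$ for every $\lambda$-map $s'$ with values in $M$.
\item[(iii)] If $s$ is transverse and pointed, then $s^!\F$ is a family and $\diff s$ identifies $Q(s^!\F)$ with $Q(\F)$.
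\end{enumerate}
\end{lem}
\begin{proof}
(i) Let $v_1,\dots,v_r$ be the columns of $\rho$. If $\diff s(X)=\sum a_i\,v_i\circ s$ and $\diff s(X')=\sum b_i\,v_i\circ s$, then
$$\diff s[X,X']=\sum_i\big(X(b_i)-X'(a_i)\big)v_i\circ s+\sum_{i,j}a_ib_j\,[v_i,v_j]\circ s .$$

(ii) The first assertion is the definition of transversality. It shows that both modules in the second are the kernel of the same map to $s'^*s^*\nu(\F)$.

(iii) Let $m=\dim M$. The matrix $(\diff s,\rho\circ s)$ is onto, so its kernel is free of rank $m$. This kernel projects onto $s^!\F$, which therefore has $m$ generators. By (ii), their matrix has cokernel $Q(\F)$ along $x=0$. This space is finite-dimensional, so the determinant is not identically zero there.
\end{proof}

The decomposition (\ref{eq:split}), Proposition \ref{prop:inv} and the construction of pull-backs remain valid, with the same proofs, when all data depend analytically on a further parameter $t$. The hypotheses are then imposed at $t=0$ only, and pull-back by a transverse map commutes with setting $t=0$.

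\section{The Nijenhuis tensor of a family: classification and first examples}

In this section we attach a Nijenhuis tensor to every family, and we show that all Nijenhuis tensors are obtained, each from exactly one minimal family. Informally, the underlying manifold is the space of curves $\lambda\mapsto y(\lambda)$ modulo the flows of $\F$, and the tensor is multiplication by $\lambda$.

\begin{defn}
A \emph{slice} of a family $\F$ on $Y$ is a pointed $\lambda$-map $s:M\to Y$ such that $\diff s(0,\lambda)$ induces an isomorphism $T_0M\to Q(\F)$.
\end{defn}

Slices exist: take $s=\sum x_jp_j(\lambda)$, where the $p_j\in\K[\lambda]^r$ represent a basis of $Q(\F)$.

\begin{prop}\label{prop:constr}
Let $s:M\to Y$ be a slice of $\F$. Then $s$ is transverse, and there is a unique $(1,1)$-tensor $N$ on $M$ such that $s^!\F=\F_N$. It is Nijenhuis, and $N(0)$ is multiplication by $\lambda$ on $Q(\F)$.
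\end{prop}
\begin{proof}
By Lemma \ref{lem:div}, $\diff s:\X_M\to s^*\nu(\F)$ is an isomorphism of $\K\{x\}$-modules. In particular $s$ is transverse. Let $N$ correspond to multiplication by $\lambda$ under this isomorphism. Then $N(0)$ is as stated, hence nilpotent, and $\F_N\subset s^!\F$. Since $s^!\F\cap\X_M=0$, equality follows from (\ref{eq:split}). Lemma \ref{lem:pull}(i) and Proposition \ref{prop:inv} give the rest.
\end{proof}

\begin{thm}\label{thm:main}
Up to isomorphism, the tensor of Proposition \ref{prop:constr} does not depend on the slice; we denote it by $N(\F)$. The assignment $\F\mapsto N(\F)$ induces a bijection between:
\begin{enumerate}
\item[(i)] isomorphism classes of minimal families of degree $n$ on $(\K^r,0)$;
\item[(ii)] isomorphism classes of Nijenhuis germs $N$ on $(\K^n,0)$ such that $N(0)$ is nilpotent with $r$ Jordan blocks.
\end{enumerate}
The sizes of the blocks are the orders of the elementary divisors of $\rho(0,\lambda)$. The inverse bijection is $N\mapsto\iota^!\F_N$, where $\iota$ is the inclusion of any linear complement of $\im N(0)$.
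\end{thm}

For the proof we need to compare slices.

\begin{lem}\label{lem:moser}
Let $S(x,t,\lambda)$ be a germ whose restriction to $t=0$ is a slice of $\F$. There are a unique $t$-dependent tensor $N_t$ and a unique $t$-dependent vector field $\xi_t$ on $M$, both independent of $\lambda$, such that
$$S^!\F=\F_{N_t}\qquad\text{and}\qquad \partial_tS+\diff S(\xi_t)\in\im(\rho\circ S).$$
The flow $\phi_t$ of $\xi_t$ satisfies $\phi_t^*N_t=N_0$. If $S(0,t,\lambda)\equiv0$, then $\phi_t(0)=0$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:div} in the variables $(x,t)$, the map $\diff S:\X_M\{t\}\to S^*\nu(\F)$ is an isomorphism. This defines $\xi_t$, and it defines $N_t$ as in Proposition \ref{prop:constr}.

Now regard $t$ as a coordinate and $S$ as a $\lambda$-map on $M\times\K$. The pull-back of $\F$ to $M\times\K$ contains $w=\partial_t+\xi_t$ and the fields $(N_t-\lambda)\partial_{x_j}$. By Lemma \ref{lem:pull}(i), it contains
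$$[w,(N_t-\lambda)\partial_{x_j}]=(\partial_tN_t+\mathcal L_{\xi_t}N_t)\partial_{x_j}+(N_t-\lambda)[w,\partial_{x_j}].$$
This field has no $\partial_t$ component, so it lies in $\F_{N_t}$. The first term on the right is independent of $\lambda$, hence zero by (\ref{eq:split}). Thus $\phi_t^*N_t$ is constant in $t$.

If $S(0,t,\lambda)\equiv0$, then $\partial_tS$ vanishes at $x=0$, and so does $\xi_t$.
\end{proof}

\begin{proof}(of Theorem \ref{thm:main})
Let $s,s'$ be two slices of a family $\F$, minimal or not. After a linear change of coordinates, they are defined on the same $M$ and induce the same isomorphism $T_0M\to Q(\F)$. Then $(1-t)s+ts'$ is a slice for all $t\in[0,1]$. By Lemma \ref{lem:moser}, the isomorphism class of its tensor is locally constant in $t$. Hence $N(\F)$ is well defined.

Let $\iota$ be a pointed $\lambda$-map transverse to $\F$, and $s$ a slice of $\iota^!\F$. By Lemma \ref{lem:pull}, $\iota\circ s$ is a slice of $\F$ with the same pull-back. Therefore
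\begin{equation}\label{eq:morita}
N(\iota^!\F)\simeq N(\F).
\end{equation}
In particular, isomorphic families have isomorphic tensors. The assertion on Jordan blocks follows from Proposition \ref{prop:constr}.

Let $N$ be as in (ii), and let $\iota:Y_0\to M$ be the inclusion of a complement of $\im N(0)$. It is transverse to $\F_N$. The family $\iota^!\F_N$ is minimal, because the quotient of $Q(\iota^!\F_N)$ by $\lambda$ is $\coker N(0)$, whose dimension is $\dim Y_0$. The map $s(x,\lambda)=x$ is a slice of $\F_N$, so $N(\F_N)\simeq N$. By (\ref{eq:morita}), $N(\iota^!\F_N)\simeq N$.

Conversely, let $\F$ be a minimal family on $Y$ with $N(\F)\simeq N$. It has a slice $s:M\to Y$ with $s^!\F=\F_N$. By minimality, $Q(\F)/\lambda Q(\F)=T_0Y$. Hence $\diff s(0,0)$ is onto, with kernel $\im N(0)$. It follows that $s\circ\iota$ is an invertible pointed $\lambda$-map, and $(s\circ\iota)^!\F=\iota^!\F_N$. So $\F\simeq\iota^!\F_N$.
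\end{proof}

It is convenient to allow a base curve other than $y=0$. Let $\F$ be closed under the bracket and generated by the columns of a square matrix $\rho$. Let $c(\lambda)$ be a curve with $c(0)=0$ and $\det\rho(c(\lambda),\lambda)\not\equiv0$. The translation by $c(\lambda)$ turns $\F$ into a family, which we denote by $(\F,c)$.

\begin{cor}\label{cor:real}
Let $A$ be a Lie algebroid over $(\K^r,0)$ whose anchor is generically invertible and vanishes at the origin. For some $k$, the product $A\times T\K^k$ is isomorphic to $(TM,[.,.]_N,N)$, for a Nijenhuis tensor $N$.
\end{cor}
\begin{proof}
Let $\F$ be generated by the image of the anchor, and choose a curve $c$ as above. Let $s$ be a slice of $(\F,c)$ and $N$ its tensor. Then $s(\cdot,0)$ is a submersion. Setting $\lambda=0$ in $\nu(\F_N)\simeq s^*\nu(\F)$, we see that $N\X_M$ is the pull-back of the image of the anchor by this submersion. Both anchors being injective on sections, this is the claim.
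\end{proof}

\begin{ex}
For $r=1$ there is no equation to satisfy: $\F$ is generated by an arbitrary field $f(y,\lambda)\partial_y$, with $f(0,\lambda)$ of order $n$. A slice is $y=x_1\lambda^{n-1}+\dots+x_n$. The choice $f=\lambda^n$ gives a constant Jordan block. The choice $f=\lambda^n+y$ gives the companion matrix of \cite{BKM}.
\end{ex}

\begin{ex}\label{ex:free}
A reduced hypersurface $D\subset(\mathbb C^r,0)$ is a \emph{free divisor} if the vector fields tangent to it form a free module. The determinant of a basis is then a reduced equation of $D$, and every plane curve is free \cite{Sai}. Assume that these fields vanish at the origin, and let $\F_D$ be the module they generate over $\mathbb C\{y,\lambda\}$.

Each curve $c\not\subset D$ through the origin gives a Nijenhuis tensor $N(\F_D,c)$. Its dimension is the intersection number of $c$ and $D$. By Theorem \ref{thm:main}, this tensor determines $D$ up to isomorphism.

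For the cusp $y_1^2=y_2^3$, a basis is $3y_1\partial_1+2y_2\partial_2$, $3y_2^2\partial_1+2y_1\partial_2$. With $c=(\lambda,0)$ and the slice $y=(\lambda+x_1,x_2)$, we get
$$N=-\begin{pmatrix}x_1&\frac32x_2^2\\[2pt] \frac23x_2&x_1\end{pmatrix}.$$
\end{ex}

\section{The case of Poisson-Nijenhuis structures}

In this section we prove the analogue of Theorem \ref{thm:main} for Poisson-Nijenhuis structures whose Poisson tensor is invertible. The symplectic form is recovered as a residue.

Such a structure is the same as a \emph{symplectic $\Omega N$-structure}. This is a pair $(\omega,N)$, where $\omega$ is symplectic, $N$ is Nijenhuis, and $\omega(N\cdot,\cdot)$ is a closed $2$-form. All the forms $\omega_k:=\omega(N^k\cdot,\cdot)$ are then closed \cite{KM}. The splitting recalled in Section 1 is orthogonal for $\omega$, so we keep the assumption that $N(0)$ is nilpotent.

\begin{defn}
A \emph{Poisson family} on $Y$ is a Poisson bivector $\pi(y,\lambda)$ depending on $\lambda$, with $\det\pi(0,\lambda)\not\equiv0$. It is \emph{minimal} if $\pi(0,0)=0$. An \emph{isomorphism} is an invertible pointed $\lambda$-map preserving the bivectors.
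\end{defn}

We view $\pi$ as a map from $1$-forms to vector fields. Its image $\F_\pi$ is a family, and the \emph{degree} of $\pi$ is that of $\F_\pi$. Let $\sigma_\pi$ be the meromorphic $2$-form defined by $\sigma_\pi(\pi\alpha,\cdot)=\alpha$. The Poisson condition is equivalent to $\diff\sigma_\pi=0$.

Let $u=g(x,\lambda)/h(x,\lambda)$, with $h(0,\lambda)\not\equiv0$. We set
$$\Res u:=\frac1{2\pi i}\oint_{|\lambda|=\varepsilon}u\,d\lambda\ \in\K\{x\},$$
where $\varepsilon$ is small, and we complexify if $\K=\mathbb R$. We shall use the following fact:
\begin{equation}\label{eq:res}
\text{if $\Res(\lambda^ku)=0$ for all $k\geq0$, then $u$ is analytic.}
\end{equation}
Indeed, by Weierstrass division, $u$ is the sum of an analytic function and of a rational function of $\lambda$ vanishing at infinity. These residues are the Laurent coefficients of the latter at infinity.

A symplectic $\Omega N$-structure defines a Poisson family, the pencil $\Pi=(\lambda-N)\circ\omega^{-1}$. In fact, $\sigma_\Pi=\omega((\lambda-N)^{-1}\cdot,\cdot)$ is rational in $\lambda$ and equals $\sum_k\omega_k\lambda^{-k-1}$ for large $\lambda$, so it is closed. Moreover,
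\begin{equation}\label{eq:pencil}
\F_\Pi=\F_N,\qquad \Res(\lambda^k\sigma_\Pi)=\omega_k .
\end{equation}

\begin{prop}\label{prop:omega}
Let $\pi$ be a Poisson family, $s$ a slice of $\F_\pi$ and $N$ its tensor. Set $\omega:=\Res s^*\sigma_\pi$. Then $(\omega,N)$ is a symplectic $\Omega N$-structure, and $\omega_k=\Res(\lambda^ks^*\sigma_\pi)$ for all $k\geq0$.
\end{prop}
\begin{proof}
Let $r=\dim Y$. For $u,u'\in\K\{x,\lambda\}^r$, set $\langle u,u'\rangle=\Res\,(\sigma_\pi\circ s)(u,u')$. This vanishes when $u\in\im(\pi\circ s)$, because the integrand is then analytic. So it defines a skew-symmetric $\K\{x\}$-bilinear form on $s^*\nu(\F_\pi)$, for which $\lambda$ is self-adjoint.

This form is non-degenerate at $x=0$. Indeed, if $u(\lambda)$ is in its kernel, then $\sigma_\pi(u,\cdot)$ is analytic in $\lambda$ by (\ref{eq:res}), and so $u\in\im\pi(0,\lambda)$.

Under the isomorphism $\diff s:\X_M\to s^*\nu(\F_\pi)$, the form becomes $\omega$ and $\lambda$ becomes $N$. This gives the formula for $\omega_k$. These forms are closed, since $\diff$ commutes with $\Res$.
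\end{proof}

\begin{thm}\label{thm:poisson}
The construction of Proposition \ref{prop:omega} induces a bijection between:
\begin{enumerate}
\item[(i)] isomorphism classes of minimal Poisson families of degree $n$ on $(\K^r,0)$;
\item[(ii)] isomorphism classes of symplectic $\Omega N$-structures on $(\K^n,0)$ such that $N(0)$ is nilpotent with $r$ Jordan blocks.
\end{enumerate}
The inverse bijection takes $(\omega,N)$ to the Poisson structure induced by $(\lambda-N)\circ\omega^{-1}$ on any linear complement of $\im N(0)$.
\end{thm}
\begin{proof}
We first show that, for any Poisson family, the class of $(\omega,N)$ does not depend on the slice. In the proof of Lemma \ref{lem:moser}, consider the closed $2$-form $\Omega=\Res S^*\sigma_\pi$ on $M\times\K$. Since $\diff S(w)\in\im(\pi\circ S)$, we have $\Omega(w,\cdot)=0$. So the flow of $w$ preserves $\Omega$, and $\phi_t$ identifies the symplectic forms as well as the tensors. We conclude by interpolating between slices, as before.

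Let $(\omega,N)$ be as in (ii), with pencil $\Pi$, and let $\iota:Y_0\to M$ be the inclusion of a complement of $\im N(0)=\im\Pi(0,0)$. In linear coordinates adapted to $Y_0$, write
$$\Pi|_{Y_0}=\begin{pmatrix}A&B\\-B^T&C\end{pmatrix},$$
where $C$ is the restriction of $\Pi$ to the annihilator of $Y_0$. This annihilator is a complement of $\ker\Pi(0,0)$, so $C$ is invertible. The induced structure is the Schur complement $\pi_0=A+BC^{-1}B^T$. Block inversion gives
$$\sigma_{\pi_0}=\iota^*\sigma_\Pi,\qquad\F_{\pi_0}=\iota^!\F_N.$$
Thus $\pi_0$ is a minimal Poisson family. If $s$ is a slice of $\F_{\pi_0}$, then $\iota\circ s$ is a slice of $\F_\Pi$ giving the same pair. The slice $x\mapsto x$ of $\F_\Pi$ gives $(\omega,N)$, by (\ref{eq:pencil}). So $\pi_0$ gives the class of $(\omega,N)$.

Now let $\pi$ be any minimal Poisson family with a slice $s$ giving $(\omega,N)$. By Proposition \ref{prop:omega}, (\ref{eq:pencil}) and (\ref{eq:res}), the form $s^*\sigma_\pi-\sigma_\Pi$ is analytic. As in the proof of Theorem \ref{thm:main}, $s\circ\iota$ is invertible. So $\pi$ is isomorphic to a Poisson family $\pi_1$ on $Y_0$ with
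$$\sigma_{\pi_1}=\sigma_{\pi_0}+\beta,$$
where $\beta$ is analytic and closed.

It remains to apply Moser's argument. Write $\beta=\diff\alpha$, with $\alpha$ vanishing along $y=0$. Since $\pi_0(0,0)=0$, the inverse $\pi_t=\pi_0(1+t\beta\pi_0)^{-1}$ of $\sigma_{\pi_0}+t\beta$ is analytic for all $t\in[0,1]$. The field $-\pi_t\alpha$ is analytic and vanishes along $y=0$. Its time-one flow is a pointed $\lambda$-map pulling $\sigma_{\pi_1}$ back to $\sigma_{\pi_0}$. Hence $\pi\simeq\pi_0$.
\end{proof}

\begin{cor}
Let $\pi$ be a generically non-degenerate analytic Poisson germ vanishing at the origin. The product of $\pi$ with a symplectic germ of suitable dimension is compatible with a non-degenerate Poisson structure.
\end{cor}
\begin{proof}
Regard $\pi$ as independent of $\lambda$, and translate it by a curve $c(\lambda)$ along which $\det\pi\not\equiv0$. This is a minimal Poisson family; let $(\omega,N)$ correspond to it. Setting $\lambda=0$ in Theorem \ref{thm:poisson}, we see that the transverse structure of $-N\circ\omega^{-1}$ is $\pi$. By Weinstein's splitting theorem \cite{Wei}, $-N\circ\omega^{-1}$ is the product of $\pi$ with a symplectic germ. It is compatible with $\omega^{-1}$.
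\end{proof}

\begin{ex}\label{ex:surface}
For $r=2$ there is again no equation to satisfy. The structures with two Jordan blocks are classified by the bivectors $f(p,q,\lambda)\,\partial_p\wedge\partial_q$, where $f$ is any function vanishing at the origin with $f(0,0,\lambda)\not\equiv0$.

For $f=q+\lambda^m$, a slice is given by two polynomials $p(\lambda),q(\lambda)$ of degree less than $m$. Where the roots $\lambda_i$ of $\lambda^m+q(\lambda)$ are distinct, the residue formula gives $\omega=\pm\sum_i\diff\big(p(\lambda_i)\big)\wedge\diff\lambda_i$. This is the Hilbert scheme model of \cite{GZ, Bie}.
\end{ex}

\section{Stable Nijenhuis tensors}

In this section we compare the deformations of a Nijenhuis tensor with those of its family. Stability is understood with respect to analytic deformations.

\begin{defn}
A Nijenhuis germ $N$ is \emph{stable} if the following holds. For every germ $N_t$ of Nijenhuis tensors, analytic in $(x,t)$, with $N_0=N$, there is a germ $\phi_t(x)$ with $\phi_0=\mathrm{id}$ and $\phi_t^*N_t=N$.

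A \emph{deformation} of a family $\F$ on $Y$ is a submodule $\F_t\subset\X_Y\{\lambda,t\}$, closed under the bracket, with $\dim Y$ generators that restrict at $t=0$ to generators of $\F$. The family is \emph{stable} if every deformation is of the form $\Phi^!\F$, for a germ $\Phi(y,\lambda,t)$ with $\Phi(y,\lambda,0)=y$.
\end{defn}

The maps $\phi_t$ and $\Phi$ may move the origin. In particular, the stability of $(\F,c)$ does not depend on the curve $c$.

\begin{thm}\label{thm:stable}
Let $\F$ be a minimal family. Then $N(\F)$ is stable if and only if $\F$ is stable.
\end{thm}
\begin{proof}
Let $s:M\to Y$ be a slice with tensor $N$. By the proof of Theorem \ref{thm:main}, we may assume that $Y$ is a linear complement of $\im N(0)$, that $\F=\iota^!\F_N$ and that $s\circ\iota=\mathrm{id}$.

Suppose that $\F$ is stable, and let $N_t$ be a deformation of $N$. Set $\G=\F_{N_t}$. Then $\iota^!\G$ is a deformation of $\F$, so $\iota^!\G=\Phi^!\F$.

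We use the splitting theorem for singular foliations \cite[Proposition 1.12]{AS}. It provides a retraction $p(x,\lambda,t)$ of $M$ onto $Y$ such that $\G=p^!\iota^!\G$. Its proof consists in straightening, one after the other, elements of $\G$ that do not vanish at the origin, so it holds analytically and with parameters.

Thus $\F_{N_t}=S^!\F$, with $S=\Phi\circ p$. At $t=0$, the map $S$ is pointed and transverse, and its pull-back is $\F_N$. It is therefore a slice, by Lemma \ref{lem:pull}(iii). Lemma \ref{lem:moser} provides $\phi_t$.

Suppose now that $N$ is stable, and let $\F_t$ be a deformation of $\F$. The proof of Proposition \ref{prop:constr}, with the parameter $t$, gives a deformation $N_t$ of $N$ such that $s^!\F_t=\F_{N_t}$. Choose $\phi_t$ with $\phi_t^*N_t=N$. Then
$$\F_t=\iota^!s^!\F_t=\iota^!(\phi_t^{-1})^!\F_N=(s\circ\phi_t^{-1}\circ\iota)^!\F,$$
and $s\circ\phi_t^{-1}\circ\iota$ is the identity at $t=0$.
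\end{proof}

Each stable singularity thus belongs to an infinite series of stable singularities, obtained by changing the curve. Here is a first collection of such series.

\begin{cor}
Let $D\subset(\mathbb C^2,0)$ be a simple plane curve singularity, of type $A$, $D$ or $E$. For every curve $c\not\subset D$ through the origin, the tensor $N(\F_D,c)$ is stable.
\end{cor}
\begin{proof}
Let $v_1,v_2$ generate a deformation of $\F_D$, set $\tau=(\lambda,t)$, and write $v_1\wedge v_2=f\,\partial_1\wedge\partial_2$. Then $f(\cdot,0)$ is a reduced equation of $D$. The module being closed under the bracket, we have $v_i(f)=h_if$ for some functions $h_i$.

By Cramer's rule, $f,\partial_1f,\partial_2f$ are, up to sign, the maximal minors of the $3\times2$ matrix with columns $(v_i,h_i)$. The ideal they generate has codimension two. By the Hilbert-Burch theorem its quotient ring is Cohen-Macaulay, hence free over $\mathbb C\{\tau\}$. So all the curves $f(\cdot,\tau)=0$ have the same total Tjurina number.

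Since $D$ is quasi-homogeneous, this number is the Milnor number of $D$. Consequently, in the miniversal unfolding of $D$, these curves correspond to functions all of whose critical values are zero. For a simple singularity, only the central member has this property \cite{Loo}. By versality, a coordinate change $\Psi(y,\tau)$ carries $f=0$ to $D$.

This change carries the deformed module into $\F_D$, and onto it because the determinants agree up to a unit. Composing $\Psi$ with the inverse of its restriction to $t=0$, we see that $\F_D$ is stable. Theorem \ref{thm:stable} applies.
\end{proof}

\section{Nijenhuis tensors associated to left-symmetric algebras}

In this section we obtain a normal form for Nijenhuis tensors under a condition on their first jet, and we apply it to the linearization problem.

Let $\F$ be a minimal family on $Y$, and set $V=T_0Y$. The linear parts $\partial_yv(0,0)$ of the elements $v\in\F$ form a Lie subalgebra of $\gl(V)$, of dimension at most $\dim V$. We call it the \emph{isotropy algebra} of $N=N(\F)$.

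It can be read on the first jet of $N$. We have $V=\coker N(0)$, and $N\X_M$ is the pull-back of $\F|_{\lambda=0}$ by a submersion. So the isotropy algebra consists of the maps induced on $V$ by $u\mapsto(\partial_uN)(0)a$, for $a\in\ker N(0)$.

\begin{defn}
A Lie subalgebra $\g\subset\gl(V)$ is \emph{\'etale} if $\dim\g=\dim V$ and $\g e=V$ for some $e\in V$. It is \emph{rigid} if every subalgebra close enough to $\g$ in the Grassmannian is conjugate to $\g$. We denote by $\F_\g\subset\X_V\{\lambda\}$ the module generated by the linear fields $y\mapsto Ay$, for $A\in\g$.
\end{defn}

The conjugacy class of $\g$ is a locally closed submanifold of the Grassmannian, onto which $GL(V)$ submerses. So if $\g$ is rigid, every analytic germ of subalgebras $\g(\tau)$ with $\g(0)=\g$ can be written as $g(\tau)\,\g\, g(\tau)^{-1}$, with $g$ analytic and $g(0)=1$.

\begin{thm}\label{thm:normal}
Let $N$ be a Nijenhuis germ on $(\K^n,0)$, with $N(0)$ nilpotent, whose isotropy algebra $\g$ is \'etale and rigid. Then $N$ is stable. It is isomorphic to $N(\F_\g,c)$, for a polynomial curve $c$ of degree at most $n$.
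\end{thm}

We shall deduce this from two lemmas.

\begin{lem}\label{lem:euler}
An \'etale subalgebra $\g$ has a non-zero character. If it is rigid, it contains an element whose only eigenvalue is $1$.
\end{lem}
\begin{proof}
Consider the character $\chi(A)=\tr A-\tr\ad_A$. Choose $e$ with $\g e=V$, and $A_0\in\g$ with $A_0e=e$. The isomorphism $A\mapsto Ae$ turns $\ad_{A_0}$ into $A_0-1$. So $\chi(A_0)=\dim V\neq0$.

Suppose that $\g$ is rigid. The spaces $\{A+t\chi(A)\mathrm{Id}\mid A\in\g\}$ are subalgebras, hence conjugate to $\g$ by an analytic $g(t)$. Differentiating at $t=0$, we get $X\in\gl(V)$ such that
$$[X,A]-\chi(A)\,\mathrm{Id}\in\g\qquad\text{for all }A\in\g.$$
Thus $X$ normalizes $\g+\K\,\mathrm{Id}$, hence also its radical $\mathfrak r$, and $\mathfrak r+\K X$ is solvable.

Since $\chi$ vanishes on a Levi factor, there is $A$ in the radical of $\g$ with $\chi(A)=1$. It lies in $\mathfrak r$, so $[X,A]$ is nilpotent by Lie's theorem. The element $\mathrm{Id}-[X,A]$ belongs to $\g$ and has the required property.
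\end{proof}

The use of an Euler-like vector field in the next lemma is a familiar device; see \cite{BLM}.

\begin{lem}\label{lem:linear}
Let $\G$ be a module of vector fields on $(V,0)$ depending on parameters $\tau$, and closed under the bracket. Assume that it has $r=\dim V$ generators $v_i$, vanishing at $(y,\tau)=(0,0)$. Assume also that their linear parts at $\tau=0$ span an algebra $\g$ of dimension $r$, containing an element $Z$ whose only eigenvalue is $1$.

Then, after a change of coordinates depending on $\tau$, the module $\G$ is generated by linear fields spanning subalgebras $\g(\tau)$ of dimension $r$, with $\g(0)=\g$.
\end{lem}
\begin{proof}
Choose $v\in\G$ with linear part $Z$. By the implicit function theorem, $v$ has a unique zero for each $\tau$, and we translate it to the origin. Then $v=Z(\tau)y+O(|y|^2)$, and the eigenvalues of $Z(\tau)$ are close to $1$.

Let $\psi_u$ be the flow of $v$. For small $\delta>0$ and small $(y,\tau)$, the derivative in $u$ of $e^{uZ(\tau)}\psi_{-u}(y)$ is $O(e^{(1+\delta)u-2(1-\delta)u}|y|^2)$. So this expression converges uniformly as $u\to+\infty$. Its limit is an analytic change of coordinates, tangent to the identity, after which $v=Z(\tau)y$. This is Poincar\'e's linearization.

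Let $J$ be the ideal generated by the coordinates $y$. The quotient $\X_V\{\tau\}/J^k\X_V\{\tau\}$ is the direct sum of the free $\K\{\tau\}$-modules of homogeneous fields of degree $d<k$. The operator $[v,\cdot]$ preserves each summand. At $\tau=0$, its only eigenvalue on the summand of degree $d$ is $d-1$. The characteristic polynomials on different summands are therefore comaximal, and the projections onto the summands are polynomials in $[v,\cdot]$ with coefficients in $\K\{\tau\}$.

Since $[v,\G]\subset\G$, each homogeneous component of an element of $\G$ lies in $\G+J^k\X_V\{\tau\}$ for all $k$. By Krull's intersection theorem, it lies in $\G$.

Let $\mathfrak m$ be the maximal ideal of $\K\{y,\tau\}$. Taking linear parts at $\tau=0$ defines a surjection $\G/\mathfrak m\G\to\g$, which is bijective for dimension reasons. By Nakayama's lemma, the components of degree one of the $v_i$ generate $\G$. Their brackets are linear fields in $\G$, hence combinations of them with coefficients in $\K\{\tau\}$.
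\end{proof}

\begin{proof}(of Theorem \ref{thm:normal})
Let $\F$ be the minimal family of $N$, and $\F_t$ a deformation of it. By Lemma \ref{lem:euler}, we may apply Lemma \ref{lem:linear} with $\tau=(\lambda,t)$. Together with rigidity, it gives a change of coordinates $\Psi(y,\lambda,t)$ carrying $\F_t$ to $\F_\g$.

Composing $\Psi$ with the inverse of its restriction to $t=0$, we see that $\F$ is stable. So $N$ is stable, by Theorem \ref{thm:stable}. Setting $t=0$, we get $\F\simeq(\F_\g,c)$ with $c(\lambda)=\Psi(0,\lambda,0)$.

Let $c'$ be the Taylor polynomial of $c$ of degree $n$, and set $c_u=c+u(c'-c)$ for $u\in[0,1]$. Along $c_u$, the determinant of the generators of $\F_\g$ has order $n$, while $c'-c$ is divisible by $\lambda^{n+1}$. By Cramer's rule, $\partial_uc_u=A(u,\lambda)c_u$ for an analytic $A$ with values in $\g$. The solution of $\partial_ug=Ag$, $g(0,\lambda)=1$, normalizes $\g$ and takes $c$ to $c_u$. Hence $(\F_\g,c)\simeq(\F_\g,c')$.
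\end{proof}

For $\g=\gl_1$, we recover the companion normal form of \cite{BKM}.

We now turn to the points where $N$ vanishes. The linear part of $N$ defines a product on $\mathfrak a=T_0M$ by
$$N(x)a=a\cdot x+O(|x|^2).$$
Write $\ell_a(x)=a\cdot x$. The linear tensor $N_{\mathfrak a}(x)a=a\cdot x$ is Nijenhuis, which amounts to $[\ell_a,\ell_b]=\ell_{a\cdot b-b\cdot a}$. In other words, $\mathfrak a$ is a \emph{left-symmetric algebra}. Following \cite{BKM, Kon}, we call $\mathfrak a$ \emph{non-degenerate} if every Nijenhuis germ vanishing at the origin with this linear part is isomorphic to $N_{\mathfrak a}$.

The family $\F_N$ is now minimal, and the isotropy algebra is $\ell(\mathfrak a)$. If $\mathfrak a$ has a \emph{right identity} $e$, so that $\ell_ae=a$ for all $a$, then $\ell(\mathfrak a)$ is \'etale. Conversely, every \'etale subalgebra arises in this way, from any $e$ with $\g e=V$.

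\begin{thm}\label{thm:lin}
A left-symmetric algebra $\mathfrak a$ with a right identity is analytically non-degenerate if and only if $\ell(\mathfrak a)$ is a rigid subalgebra of $\gl(\mathfrak a)$.
\end{thm}
\begin{proof}
Set $\g=\ell(\mathfrak a)$ and $V=\mathfrak a$, and let $e$ be a right identity.

Suppose that $\g$ is rigid, and let $N$ have linear part $N_{\mathfrak a}$. By Theorem \ref{thm:normal}, $N\simeq N(\F_\g,c)$. Since $N(0)=0$, all the elementary divisors along $c$ have order one. That is, $c(\lambda)=\lambda u(\lambda)$ with $\g\,u(0)=V$. By the inverse function theorem, $u(\lambda)=\exp(A(\lambda))u(0)$ for an analytic $A$ with values in $\g$. Hence $(\F_\g,c)\simeq(\F_\g,\lambda u(0))$.

For $a\in V$, let $A_a\in\g$ be defined by $A_au(0)=-a$. In the slice $y=x+\lambda u(0)$, the generators of $\F_\g$ read $A_ax-\lambda a$. So the tensor of this slice is $a\mapsto A_ax$, which is linear in $x$. Thus $N$ is isomorphic to a linear tensor, and therefore to its own linear part.

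Suppose now that $\g$ is not rigid. By the curve selection lemma, there is an analytic arc of subalgebras $\g(\lambda)$, with $\g(0)=\g$, such that $\g(\lambda)$ is not conjugate to $\g$ for small $\lambda>0$. Choose $A_a(\lambda)\in\g(\lambda)$, analytic in $\lambda$ and linear in $a$, with $A_a(0)=\ell_a$. Let $\F$ be generated by the fields $A_a(\lambda)y$.

In the coordinate $x=y+\lambda e$, these generators read
$$\rho(x,\lambda)a=a\cdot x-\lambda a+O(|x|^2+|\lambda|^2).$$
So $x$ is a slice of $(\F,-\lambda e)$, and its tensor $N$ vanishes at the origin. We have $N-\lambda=\rho\,U$ for some matrix $U(x,\lambda)$. Comparing linear terms gives first $U(0,0)=1$, and then that the linear part of $N$ is $N_{\mathfrak a}$. The same computation for the constant arc shows that $N_{\mathfrak a}=N(\F_\g,-\lambda e)$.

If $N$ were isomorphic to $N_{\mathfrak a}$, Theorem \ref{thm:main} would give an invertible $\lambda$-map $\Phi$ carrying $\F$ to $\F_\g$. Fix a small $\lambda>0$. All the fields of $\F$ vanish at $y=0$, and their linear parts there form $\g(\lambda)$. So all the fields of $\F_\g$ vanish at $\Phi(0,\lambda)$, and their linear parts there form $\g$. The differential of $\Phi$ would conjugate $\g(\lambda)$ to $\g$, a contradiction.
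\end{proof}

In the completely reducible case, the criterion reduces to linear algebra.

\begin{cor}\label{cor:red}
Let $\mathfrak a$ be a left-symmetric algebra with a right identity, which is a completely reducible module over $\g=\ell(\mathfrak a)$. Then $\mathfrak a$ is non-degenerate if and only if $\g$ contains its centralizer in $\gl(\mathfrak a)$.
\end{cor}
\begin{proof}
Let $\mathfrak c$ be the centralizer. The algebra $\g$ is reductive, and $W=\gl(\mathfrak a)/\g$ is a semisimple module. By \cite{HS},
$$H^1(\g,W)=H^1(\g)\otimes W^{\g}=H^1(\g)\otimes\mathfrak c/(\mathfrak c\cap\g).$$
If $\mathfrak c\subset\g$, this space vanishes, and $\g$ is rigid by Richardson's theorem \cite{Ric}.

Otherwise, take $C\in\mathfrak c\setminus\g$ and the non-zero character $\chi$ of Lemma \ref{lem:euler}. The arc of subalgebras $\{A+t\chi(A)C\mid A\in\g\}$ has derivative $\chi\otimes C$, a non-zero class. So it is not induced by conjugation, and $\g$ is not rigid.
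\end{proof}

\begin{ex}
A semisimple associative algebra is non-degenerate if and only if it is commutative. Indeed, the centralizer of the left multiplications is formed by the right multiplications. This recovers the theorem of \cite{BKM} on the diagonal algebra. It also shows that the algebra of $k\times k$ matrices is degenerate for $k\geq2$. Its deformations as a left-symmetric algebra, on which the argument rests, are known; see \cite{Bur}.
\end{ex}

\begin{ex}
Take a Dynkin quiver and a positive root $(d_i)$ with all $d_i>0$. The algebra $\g=(\oplus_i\gl_{d_i})/\K$ acts on the space $V$ of representations of this dimension, and it is \'etale by Gabriel's theorem; see \cite{BM}.

The arrows split $V$ into pairwise non-isomorphic absolutely irreducible modules. The quiver being a tree, their number is the dimension of the centre of $\g$. So $\g$ contains its centralizer. By Corollary \ref{cor:red}, it is rigid and the associated left-symmetric algebras are non-degenerate. By Theorem \ref{thm:normal}, all the tensors $N(\F_\g,c)$ are stable.

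The same holds for $\gl_2$ acting on binary cubic forms. It also holds for $k\times(k+1)$ matrices, acted on by $\gl_k$ on the left and by diagonal matrices on the right. These are reductive linear free divisors, whose formal rigidity as divisors was proved by Torielli \cite{Tor}.
\end{ex}

\end{document}
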